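\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[parfill]{parskip}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\Symp}{{\rm Symp}}
\newcommand{\GW}{{\rm GW}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\Rr}{{\mathcal R}}

\begin{document}
\title[Relations among Dehn twists]{Parameterized Gromov-Witten invariants and relations among four-dimensional Dehn twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use parameterized Gromov-Witten invariants to restrict the relations among Dehn twists in closed symplectic 4-manifolds. In a minimal manifold with $b_1=0$, or in a minimal K\"ahler surface, every Dehn twist has infinite order unless the manifold is $S^2\times S^2$. With the same exception, squared twists in different homology classes are independent. We also treat non-minimal manifolds and give applications to Lagrangian knots and braid group actions.
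\end{abstract}

\maketitle

\section{Introduction}

A Lagrangian sphere $L$ in a closed connected symplectic 4-manifold $(X,\om)$ determines a Dehn twist $\tau_L\in\pi_0(\Symp(X,\om))$. Its square is smoothly isotopic to the identity, so differential topology does not answer the following questions.

1) When does $\tau_L$ have infinite order?

2) Which products of squared Dehn twists can be trivial?

Our tool is the count of fiberwise holomorphic spheres in a symplectic fiber bundle, that is, the parameterized Gromov-Witten invariant of L\^e and Ono \cite{LO}. They use a bundle over $S^2$ with non-zero invariant to detect a loop of symplectomorphisms. We use the invariant as an obstruction. A relation among squared twists produces a bundle over $S^2$ whose invariants are the exponent sums of the relation, and we prove that these invariants must vanish.

We say that $X$ has {\it Lefschetz type} if multiplication by $[\om]$ is injective on $H^1(X;\R)$. This holds when $b_1(X)=0$ and for every K\"ahler surface. The words {\it rational} and {\it ruled} include blow-ups. A Lagrangian sphere is {\it admissible} if its homology class is not a difference of two exceptional classes. In a minimal manifold all Lagrangian spheres are admissible.

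In section 2 we construct the bundle associated with a relation. In section 3 we compute its invariants and prove the vanishing theorem. In section 4 we deduce the following results.

\medskip

{\bf Theorem \ref{main}.} {\it Let $(X,\om)$ have Lefschetz type and be neither rational nor ruled. Suppose that $\tau_{L_1}^{2k_1}\cdots\tau_{L_m}^{2k_m}=1$ in $\pi_0(\Symp(X,\om))$. Then for every admissible Lagrangian sphere $L$, the sum of the $k_j$ with $[L_j]=\pm[L]$ is zero.}

\medskip

{\bf Theorem \ref{order}.} {\it Let $(X,\om)$ have Lefschetz type.

a) If $X$ is neither rational nor ruled, the twist along any admissible Lagrangian sphere has infinite order.

b) If $X$ is minimal, a Dehn twist has finite order if and only if $X$ is $S^2\times S^2$.}

\medskip

We also show that the group generated by squared twists has abelianization of infinite rank for every complete intersection surface with $p_g>0$ (Theorem \ref{infinite}), and that Seidel's knotted Lagrangian spheres remain knotted in the manifolds of Theorem \ref{main} (Theorem \ref{knots}). An Appendix contains the facts we need about holomorphic spheres in $X$.

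Using Floer homology, Seidel proved that $\tau_L^2\neq1$ when $X$ is simply connected, minimal and irrational with $b_2\ge3$ \cite[Corollary 2.9]{Se08}. To our knowledge, infinite order has been established only in special families. These include K3 and Enriques surfaces \cite{Se00}, vanishing cycles in many hypersurfaces \cite{To}, and certain rational surfaces \cite{Ev,LLW}. For K3 surfaces much more is known \cite{SS,Sm}. In particular Mu\~noz-Ech\'aniz \cite{ME} proved by Seiberg-Witten theory that squared twists in different classes are independent, even in the abelianization of the smoothly trivial symplectic mapping class group. His results for other manifolds concern the fundamental group of the space of symplectic forms, where no conclusion about $\pi_0(\Symp)$ is immediate.

Several ideas in the proof come from earlier work. Resolving a node to obtain a two-parameter family with one $(-2)$-curve is due to Kronheimer \cite{Kr}. Seidel \cite{Se08} showed that $\tau_L^2$ becomes trivial after a perturbation of $\om$. He also discussed in this connection two-parameter Gromov-Witten invariants and the deformation of the quantum product which they define, and our strategy grows out of that discussion; see also Buse \cite{Bu}. The vanishing theorem adapts McDuff's use of associativity in the total space of a Hamiltonian fibration \cite{Mc00}. In her ring splitting theorem the vanishing of fiberwise invariants is a hypothesis, whereas here it is the conclusion.

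\section{Dehn twists and fiber bundles over the sphere}

In this section we turn a relation among squared twists into a Hamiltonian fibration over $S^2$ whose fiberwise spheres of small area are known explicitly. Throughout, cohomology has real coefficients, and $H_2$ means integral homology modulo torsion.

\subsection{Dehn twists}

Let $T=\{(u,v)\in\R^3\times\R^3:|u|=1,\ u\cdot v=0\}$, with the form $\sum du_k\wedge dv_k$, and let $T_\lambda=\{|v|<\lambda\}$. Off the zero section there is the Hamiltonian circle action
$$\sigma_\theta(u,v)=\Big(u\cos\theta+\frac{v}{|v|}\sin\theta,\ v\cos\theta-|v|u\sin\theta\Big).$$
Identify a neighborhood of $L$ with $T_\lambda$. Choose a function $\chi$ which equals $1$ near $0$ and vanishes on $[\lambda/2,\infty)$. The twist $\tau_L$ is represented by $\sigma_{\pi\chi(|v|)}$, extended by the antipodal map on $L$ and by the identity outside $T_\lambda$.

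We use the following standard facts \cite{Se08}. The class $\tau_L$ depends only on the Lagrangian isotopy class of $L$, and $\phi\tau_L\phi^{-1}=\tau_{\phi(L)}$ for every symplectomorphism $\phi$. We have $[L]^2=-2$, and $\tau_L$ acts on $H_2(X)$ by the reflection $x\mapsto x+(x\cdot[L])[L]$. The square $\tau_L^2$ is smoothly isotopic to the identity.

\subsection{A bundle over the disk}

The next model is the simultaneous resolution of a node, written in the coordinates used in \cite[\S1]{Se03}.

Write $z=x+iy\in\C^3$, $Q(z)=\sum z_k^2$ and $\mu(z)=x\times y$. Let $Y$ be a small resolution of $\{(z,t)\in\C^3\times\C:Q(z)=t^2\}$. Thus $Y$ is the total space of a bundle $p:\mathcal O(-1)^{\oplus2}\to\C P^1$, and its zero section $C$ is the preimage of the singular point. The function $t:Y\to\C$ is a holomorphic submersion, being linear and non-zero on each fiber of $p$. The curve $C$ lies in $t^{-1}(0)$, where its normal bundle is $\mathcal O(-2)$.

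Let $\om_Y$ be the pull-back to $Y$ of the standard form of $\C^3$. On the fibers of $t$ it is K\"ahler away from $C$. For every $c>0$ the form $\om_Y+c\,p^*\om_{FS}$ is K\"ahler on all the fibers. Here $\om_{FS}$ has area $1$.

\begin{lemma}\label{disk}
Let $L\subset X$ be an oriented Lagrangian sphere. There is a smooth fiber bundle $Z$ over the closed unit disk $D$, with a smooth family $\om^0$ of closed 2-forms on the fibers and an identification $(Z_1,\om^0)=(X,\om)$, such that:

a) an open subset of $Z$ is identified, over $D$, with a neighborhood of $C$ in $Y$, and there $\om^0=\om_Y$;

b) $\om^0$ is non-degenerate away from $C$, and the symplectic monodromy around $\p D$ is $\tau_L^{2}$;

c) $C$ is homologous to $L$ in $Z$.
\end{lemma}

\begin{proof}
If $Q(z)$ is real and positive, put $\phi(z)=(x/|x|,\,|x|y)$. Since $x\cdot y=0$, this map pulls $v\cdot du$ back to $y\cdot dx$. It is therefore a symplectomorphism from each positive level set of $Q$ onto $T$, and $|v|=|\mu|$. For $t=|t|e^{i\theta}\ne0$ we obtain a symplectomorphism $\phi_t(z)=\phi(e^{-i\theta}z)$ from the fiber $Y_t$ onto $T$.

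If $\mu(z)\ne0$, there is a unique orthonormal pair $e_1,e_2$ with $e_1\times e_2=\mu/|\mu|$ such that
$$\sqrt2\,z=A(e_1+ie_2)+B(e_1-ie_2),\qquad A>0,\quad B\in\C.$$
Then $Q(z)=2AB$ and $2|\mu|=A^2-|B|^2$. Put $\psi(z)=(e_1,|\mu|e_2)$. The last two equations determine $A$ and $B$ smoothly from $Q$ and $|\mu|$. Hence $(t,\psi)$ is a diffeomorphism from $\{\mu\ne0\}\subset Y$ onto $\C\times(T\setminus S^2)$.

We have $\psi=\phi$ when $Q>0$, and $\psi(e^{i\theta}z)=\sigma_{-\theta}\psi(z)$. It follows that
$$\psi=\sigma_{-\theta}\circ\phi_t\quad\text{on } Y_t\cap\{\mu\neq0\},\qquad t=|t|e^{i\theta}\neq0.$$
So $\psi$ is symplectic on these fibers, and by continuity on the fiber over $0$.

Let $N=\{|t|\le1,\ |\mu|<\lambda\}\subset Y$. Define $Z$ by gluing $N$ to $D\times(X\setminus\overline{T_{\lambda/2}})$, using $(t,\psi)$ on the set $\lambda/2<|\mu|<\lambda$. The identity $|z|^4=|Q|^2+4|\mu|^2$ shows that $Z$ is compact. Thus the submersion $Z\to D$ is a fiber bundle. The forms $\om_Y$ and $\om$ fit together to give $\om^0$.

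Define a symplectomorphism $F_\theta:Z_{e^{i\theta}}\to X$ by $\sigma_{-\theta(1-\chi(|v|))}\circ\phi_{e^{i\theta}}$ on $N$, and by the identity on the other piece. We identify $Z_1$ with $X$ by $F_0$. The monodromy is $F_{2\pi}F_0^{-1}=\sigma_{2\pi\chi(|v|)}=\tau_L^2$.

Finally, $N$ is a bundle over $D$ with fiber $T_\lambda$. Since $C$ has square $-2$ in its fiber, $[C]=\pm[L]$. To change the sign, compose the embedding of $T_\lambda$ with $(u,v)\mapsto(-u,-v)$. This reverses the orientation of the zero section and does not change $\tau_L$.
\end{proof}

Whether the monodromy in b) is called $\tau_L^2$ or its inverse depends on a convention. The other convention changes an overall sign below and affects no conclusion.

\subsection{The bundle associated with a relation}\label{relation}

Let $(X,\om)$ have Lefschetz type, and suppose that
\begin{equation}\label{rel}
\tau_{L_1}^{2\epsilon_1}\cdots\tau_{L_m}^{2\epsilon_m}=1,\qquad \epsilon_j=\pm1,\quad m\geq1.
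\end{equation}
Choose $a\in H^2(X)$ which is non-zero on every $[L_j]$. Orient $L_j$ so that its class $\alpha_j$ satisfies $a(\alpha_j)>0$. Then $\alpha_j=\pm\alpha_k$ only if $\alpha_j=\alpha_k$.

Take disjoint disks $D_1,\dots,D_m$ in $S^2$. By (\ref{rel}) there is a symplectic fiber bundle with fiber $(X,\om)$ over their complement, with monodromy $\tau_{L_j}^{2\epsilon_j}$ around $\p D_j$. Identify $D_j$ with $D$, preserving the orientation if $\epsilon_j=1$ and reversing it if $\epsilon_j=-1$. Over $D_j$ glue in the bundle which Lemma \ref{disk} associates with $L_j$.

We obtain a smooth bundle $\pi:P\to S^2$ with fiber $X$, and a smooth family $\om^0$ of closed forms on its fibers. All monodromies act trivially on homology, so the homology of each fiber is canonically that of $X$. The forms $\om^0$ have class $[\om]$. They are symplectic away from spheres $C_1,\dots,C_m$, which lie in distinct fibers and have classes $\alpha_1,\dots,\alpha_m$.

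\begin{lemma}\label{wang}
The restriction $H^2(P)\to H^2(X)$ is surjective.
\end{lemma}

\begin{proof}
The image is the kernel of the Wang homomorphism $\p:H^*(X)\to H^{*-1}(X)$, which is a derivation. Let $\ell\in H^2(X)$ be dual to $L_1$. Since $H^1(L_1)=0$, we have $\ell\cup H^1(X)=0$, and so $\p(\ell^2)=2\ell\cup\p\ell=0$. As $\ell^2\ne0$, the map $\p$ vanishes on $H^4(X)$. Therefore $2b\cup\p b=\p(b^2)=0$ for every $b\in H^2(X)$.

For $b$ close to $[\om]$, multiplication by $b$ is injective on $H^1(X)$, so $\p b=0$. Such classes span $H^2(X)$.
\end{proof}

By a {\it Hamiltonian fibration} over $S^2$ we mean a smooth bundle whose total space has a symplectic form that is non-degenerate on the fibers. A tame almost complex structure on the total space is {\it fibered} if the projection is holomorphic. Curves contained in a fiber are called {\it vertical}.

\begin{proposition}\label{bundle}
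There are a symplectic form $\Om$ making $P$ a Hamiltonian fibration and a fibered almost complex structure $\hat J$ with the following properties.

a) The form on the reference fiber is deformation equivalent to $\om$.

b) Near $C_j$ the vertical part of $\hat J$ is the fiberwise complex structure of $Y$.

c) A non-constant vertical $\hat J$-holomorphic sphere of area at most $\max_j\Om(\alpha_j)$ is a cover of one of the $C_j$.
\end{proposition}

\begin{proof}
By Lemma \ref{wang} there is a closed 2-form $\kappa$ on $P$ whose restriction to a fiber has class $a$. After adding an exact form, we may assume that $\kappa=a(\alpha_j)\,p^*\om_{FS}$ near $C_j$. Put $\om^s=\om^0+s\kappa$ on the fibers.

Choose neighborhoods $O'\Subset O$ of $\bigcup C_j$ in $P$, such that the closure of $O$ lies in the model regions and this formula for $\kappa$ holds on $O$. Choose a fiberwise almost complex structure $J$ which is that of $Y$ on $O$ and is compatible with $\om^0$ outside $\bigcup C_j$. On $O$ the form $\om^s$ tames $J$ for all $s>0$. Fix a metric on $P$. By compactness there are $s_0,c>0$ such that
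\begin{equation}\label{tame}
\om^s(\xi,J\xi)\ge c|\xi|^2\qquad(0\le s\le s_0)
\end{equation}
for all vertical vectors $\xi$ outside $O'$. Thus $\om^s$ is fiberwise symplectic and tames $J$ for $0<s\le s_0$.

Consider a non-constant vertical $J$-sphere passing through a point outside $O$. Take a ball in the fiber around this point, of a fixed small radius and disjoint from $O'$. The sphere must leave the ball, because $\om^s$ is exact there. By the monotonicity lemma and (\ref{tame}), its $\om^s$-area is at least some $\hbar>0$ which is independent of $s\in(0,s_0]$.

A non-constant vertical sphere contained in $O$ covers some $C_j$, since its projection to $\C^3$ is constant. Now $\om(\alpha_j)=0$, so $\om^s(\alpha_j)=s\,a(\alpha_j)$. Fix $s\in(0,s_0]$ such that all these numbers are less than $\hbar$.

By Lemma \ref{wang} the class $[\om]+sa$ extends to $P$. Thurston's construction \cite[Chapter 6]{MS17} then gives a symplectic form $\Om$ on $P$ which restricts to $\om^s$ on the fibers and is positive on their $\Om$-orthogonal complement. Let $\hat J$ be $J$ on the fibers and the lift of the complex structure of $S^2$ on this complement.
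\end{proof}

\section{Parameterized Gromov-Witten invariants}

In this section we compute the vertical invariants of the bundle just constructed. We then show that such invariants often vanish for every Hamiltonian fibration over $S^2$.

\subsection{Conventions and known facts}

Let $(P,\Om)\to S^2$ be a Hamiltonian fibration with closed connected 4-dimensional fiber $X$. Both $P$ and $X$ are semipositive, so their genus zero invariants $\GW^P_A$ and $\GW^X_A$ are defined without virtual cycles \cite[Chapters 7 and 11]{MS12}. They are deformation invariant, satisfy the divisor axiom, and define commutative associative quantum products on even cohomology. We add together the invariants of classes which differ by torsion. After a small perturbation of $\Om$ we may assume that $\Om:H_2(P)\to\R$ is injective.

Let $r:H^*(P)\to H^*(X)$ be the restriction, and let $i:H^*(X)\to H^{*+2}(P)$ be the Gysin map. The Wang sequence gives $\ker r={\rm im}\,i$. We have $\int_Px\cup i(w)=\int_Xr(x)\cup w$. Put $f=i(1)$, so that $f(A)$ is the degree of $A\in H_2(P)$ over $S^2$. Computing with a fibered structure shows that $\GW^P_A=0$ if $f(A)<0$. The classes with $f(A)=0$ come from $H_2(X)$ and are called vertical.

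Let $\Lambda$ be the Novikov field of sums $\sum c_Aq^A$, with $A\in H_2(P)$ and $c_A\in\R$, having only finitely many non-zero terms below each value of $\Om(A)$. We write $*$ for the quantum products on $H^{ev}(P)\otimes\Lambda$ and $H^{ev}(X)\otimes\Lambda$.

We use three results on Hamiltonian fibrations over $S^2$ \cite{Se97,LMP,Mc00}. For 4-dimensional fibers the semipositivity assumptions of \cite{Se97,LMP} always hold.

(A) The map $r$ is surjective. In particular $H_2(X)\subset H_2(P)$.

(B) If $A$ is vertical, then $\GW^P_A(x,y,i(w))=\GW^X_A(r(x),r(y),w)$.

(C) The Seidel map, that is, the $\Lambda$-linear endomorphism $\Psi$ of $H^{ev}(X)\otimes\Lambda$ defined by
$$\int_X\Psi(v)\cup w=\sum_{f(A)=1}\GW^P_A(i(v),i(w))\,q^A,$$
is injective.

\subsection{The invariants of a relation}

For a vertical class $A$ with $c_1(A)=0$, the vertical spheres in class $A$ have expected dimension zero. Their signed count is the parameterized invariant $I^P_{0,0,A}$ of \cite{LO}. The next lemma computes this count and expresses it as an invariant of the total space.

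\begin{lemma}\label{count}
Let $P$ be the fibration of Proposition \ref{bundle}, and let $\alpha$ be one of the classes $\alpha_j$. For every $y\in H^2(P)$,
$$\GW^P_\alpha(y,y,y)=y(\alpha)^3\sum_{j:\ \alpha_j=\alpha}\epsilon_j.$$
\end{lemma}

\begin{proof}
Every component of a $\hat J$-stable map in class $\alpha$ is vertical. By Proposition \ref{bundle}.c and connectedness, the map covers a single $C_j$, with some total degree $d$. Since $\alpha=d\alpha_j$ and both $\alpha$ and $\alpha_j$ have square $-2$, we get $d=1$. So the moduli space consists of the embedded spheres $C_j$ with $\alpha_j=\alpha$.

Let $C_j$ lie over $b\in S^2$. The linearized operator along $C_j$ preserves the vertical subbundle. There it is the Dolbeault operator of $\mathcal O(2)\oplus\mathcal O(-2)$. On the trivial quotient bundle it is the standard $\bar\p$, which is surjective with kernel $T_bS^2$. Thus $C_j$ is regular exactly when the connecting map
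$$T_bS^2\longrightarrow H^1(C_j;\mathcal O(-2))\cong\C$$
is an isomorphism. In that case its sign is the orientation character of this map.

The connecting map is the derivative in $b$ of the fiberwise Cauchy-Riemann equation. It depends only on the vertical part of $\hat J$, so it can be computed in $Y$. There it is complex linear in the coordinate $t$. It is bijective because the normal bundle $\mathcal O(-1)^{\oplus2}$ of $C$ has no cohomology. The coordinate $t$ gives the orientation of $S^2$ if and only if $\epsilon_j=1$. Hence $C_j$ is regular with sign $\epsilon_j$, and each of the three marked points contributes the factor $y(\alpha)$.
\end{proof}

\subsection{A vanishing theorem}

\begin{theorem}\label{vanish}
Let $P\to S^2$ be a Hamiltonian fibration with closed connected 4-dimensional fiber $X$. Let $y\in H^2(P)$ and $\bar y=r(y)$. Suppose that $\bar y\cup\bar y=0$, and that $\bar y*v=\bar y\cup v$ for all $v\in H^{ev}(X)$. Then $\GW^P_A(y,y,y)=0$ for every vertical class $A$.
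\end{theorem}

\begin{proof}
Write the quantum product of $P$ as $*_0+*_1+\cdots$, where $*_d$ collects the classes $A$ with $f(A)=d$. By (B), for $x,x'\in H^{ev}(P)$ we have
\begin{equation}\label{vertical}
r(x*_0x')=r(x)*r(x'),\qquad f*_0x=i(r(x)).
\end{equation}
The part of the associativity law of degree one over $S^2$ gives
$$(f*_0x)*_1x'+(f*_1x)*_0x'=f*_0(x*_1x')+f*_1(x*_0x').$$
Apply $r$, and use (\ref{vertical}) and $r(f)=0$. We obtain
\begin{equation}\label{wdvv}
r\big(i(r(x))*_1x'\big)+r(f*_1x)*r(x')=r\big(f*_1(x*_0x')\big).
\end{equation}

Let $\p_y$ be the derivation of $\Lambda$ given by $\p_yq^A=y(A)q^A$. Let $v,w\in H^{ev}(X)$. Pairing with $w$ and using the divisor axiom for the classes with $f(A)=1$, we find
\begin{equation}\label{divisor}
r(i(v)*_1f)=\Psi(v),\qquad r(i(v)*_1y)=\p_y\Psi(v).
\end{equation}
Put $S=\Psi(1)$. With $x=f$, equation (\ref{wdvv}) reads $S*r(x')=\Psi(r(x'))$. By (A), the map $\Psi$ is therefore quantum multiplication by $S$.

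By (\ref{vertical}) we have $r(y*_0y)=\bar y*\bar y=0$. Hence $y*_0y=i(z)$ for some $z\in H^{ev}(X)\otimes\Lambda$. Take $x=x'=y$ in (\ref{wdvv}). By (\ref{divisor}) the result is
$$\p_y(S*\bar y)+(\p_yS)*\bar y=S*z.$$
Quantum multiplication by $\bar y$ is the cup product, so it commutes with $\p_y$. Thus $S*z=2(\p_yS)\cup\bar y$. Multiplying by $\bar y$ once more gives
$$\Psi(z\cup\bar y)=S*z*\bar y=2(\p_yS)\cup\bar y\cup\bar y=0.$$
By (C) we conclude that $z\cup\bar y=0$. Therefore
$$\sum_{f(A)=0}\GW^P_A(y,y,y)\,q^A=\int_P(y*_0y)\cup y=\int_Xz\cup\bar y=0.$$
Every coefficient of the left hand side vanishes.
\end{proof}

\begin{remark}
For $X=S^2\times S^2$ the non-zero classes of square zero have non-zero quantum square, so the theorem gives no information. Indeed \cite[Theorem 4.3]{LO} provides a bundle with this fiber whose parameterized invariant in a class of square $-2$ equals $1$.
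\end{remark}

The following lemma supplies classes to which the theorem applies. It is a consequence of known results, and we give the deduction in the Appendix.

\begin{lemma}\label{classical}
Let $X$ be neither rational nor ruled. If $b\in H^2(X)$ vanishes on all exceptional classes, then $b*v=b\cup v$ for all $v\in H^{ev}(X)$.
\end{lemma}

\section{Relations among Dehn twists}

In this section we combine Lemma \ref{count} with Theorem \ref{vanish} and derive the applications. An {\it exceptional class} is the class of an embedded symplectic sphere of square $-1$. If $X$ is neither rational nor ruled, there are finitely many exceptional classes $E_1,\dots,E_n$, and they are pairwise orthogonal \cite{Mc92}.

\begin{theorem}\label{main}
Let $(X,\om)$ have Lefschetz type and be neither rational nor ruled. Suppose that $\tau_{L_1}^{2k_1}\cdots\tau_{L_m}^{2k_m}=1$ in $\pi_0(\Symp(X,\om))$. Then for every admissible Lagrangian sphere $L$,
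$$\sum_{j:\ [L_j]=\pm[L]}k_j=0.$$
\end{theorem}

\begin{proof}
By repeating spheres we bring the relation to the form (\ref{rel}). Let $P$ be the fibration of Proposition \ref{bundle}. We may assume that $[L]=\alpha$ is one of the $\alpha_j$, since otherwise, for both orientations of $L$, the sum is empty.

We first check that $\alpha$ is orthogonal to every exceptional class $E$. Suppose that $k=E\cdot\alpha\ne0$. Then $E'=\tau_L(E)=E+k\alpha$ is another exceptional class. Squaring $E'-E=k\alpha$ gives $k=\pm1$. So $\alpha=\pm(E'-E)$, which contradicts admissibility.

Identify homology and cohomology by Poincar\'e duality, and put
$$h=[\om]+\sum_l\om(E_l)E_l.$$
The class $h$ is orthogonal to all the $E_l$ and to $\alpha$. Moreover $h^2=[\om]^2+\sum_l\om(E_l)^2>0$. Choose $c>0$ with $2c^2=h^2$, and let $\bar y=h+c\alpha$. Then
$$\bar y^2=0,\qquad \bar y(E_l)=0,\qquad \bar y(\alpha)=-2c\ne0.$$

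By Lemma \ref{classical} we have $\bar y*v=\bar y\cup v$ for all $v$. This remains true for the deformation equivalent form on the fiber of $P$. By Lemma \ref{wang}, $\bar y$ extends to a class $y\in H^2(P)$. Theorem \ref{vanish} gives $\GW^P_\alpha(y,y,y)=0$, and the assertion follows from Lemma \ref{count}.
\end{proof}

\begin{theorem}\label{order}
Let $(X,\om)$ have Lefschetz type.

a) If $X$ is neither rational nor ruled, the twist along any admissible Lagrangian sphere has infinite order.

b) If $X$ is minimal, a Dehn twist has finite order if and only if $X$ is $S^2\times S^2$.
\end{theorem}

\begin{proof}
a) If $\tau_L^k=1$, then $\tau_L^{2k}=1$, and Theorem \ref{main} gives $k=0$.

b) By a) it remains to consider $\C P^2$ and the minimal $S^2$-bundles over surfaces. There is no spherical class of square $-2$ in $\C P^2$, or in an $S^2$-bundle over a surface of positive genus. Every symplectic form on $S^2\times S^2$ is diffeomorphic to a product form \cite[Chapter 13]{MS17}. If there is a Lagrangian sphere, the two factors have equal area. Then $\pi_0(\Symp)=\Z/2$ by \cite{Gr}.
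\end{proof}

For the rest of this section $X$ is as in Theorem \ref{main}. Let $\Dd\subset\pi_0(\Symp(X,\om))$ be the normal subgroup generated by the squared Dehn twists. Let $\Rr$ be the set of homology classes of admissible Lagrangian spheres, taken up to sign.

\begin{theorem}\label{infinite}
a) There is a surjective homomorphism $\Dd\to\bigoplus_{\Rr}\Z$ which sends $\tau_L^2$ to the basis element $\pm[L]$ when $L$ is admissible, and to zero otherwise.

b) If the span of $\Rr$ is not negative definite, the abelianization of $\Dd$ has infinite rank. This holds for every smooth complete intersection surface with $p_g>0$, for instance for surfaces of degree at least $4$ in $\C P^3$.
\end{theorem}

\begin{proof}
a) A conjugate of a squared twist is a squared twist, so these elements generate $\Dd$ as a group. The homomorphism is well defined by Theorem \ref{main}.

b) Suppose that $\Rr$ is finite, and let $V$ be its real span. The reflections in the elements of $\Rr$ permute $\Rr$, so they generate a finite group acting on $V$. Choose an invariant Euclidean product $\langle\ ,\ \rangle$ on $V$. Comparing the two formulas for the reflection in $\alpha\in\Rr$ gives
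$$\alpha\cdot x=-2\langle\alpha,x\rangle/\langle\alpha,\alpha\rangle\qquad(x\in V).$$
So the symmetric operator representing the intersection form has a spanning set of eigenvectors with negative eigenvalues. Thus $V$ is negative definite.

A complete intersection surface with $p_g>0$ is simply connected, minimal, and neither rational nor ruled. Its vanishing cycles are Lagrangian spheres. They span the primitive homology \cite{La}, which contains a positive subspace of dimension $2p_g$.
\end{proof}

The next theorem concerns the spheres introduced by Seidel in \cite{Se99}.

\begin{theorem}\label{knots}
Let $L,L'\subset X$ be Lagrangian spheres such that $L$ is admissible, $[L]\cdot[L']\ne0$ and $[L']\ne\pm[L]$. Then the spheres $\tau_L^{2k}(L')$, $k\in\Z$, are smoothly isotopic, but no two of them are Lagrangian isotopic.
\end{theorem}

\begin{proof}
They are smoothly isotopic because $\tau_L^2$ is smoothly trivial. It suffices to show that $k=0$ if $\tau_L^{2k}(L')$ is Lagrangian isotopic to $L'$. In that case $\tau_L^{2k}$ commutes with $\tau_{L'}$. Hence $\tau_L^{2k}\tau_{L''}^{-2k}=1$, where $L''=\tau_{L'}(L)$. The hypotheses imply that
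$$[L'']=[L]+([L]\cdot[L'])[L']\ne\pm[L].$$
Theorem \ref{main} now gives $k=0$.
\end{proof}

Let $L_1,\dots,L_n$ be Lagrangian spheres whose transverse intersections form a Dynkin diagram of type A, D or E. Their twists satisfy the braid relations \cite{Se99}. So they define a homomorphism $\rho$ from the corresponding braid group to $\pi_0(\Symp(X,\om))$. For K3 surfaces the following was proved in \cite{ME}.

\begin{corollary}
If $X$ is minimal, the kernel of $\rho$ is contained in the commutator subgroup of the pure braid group.
\end{corollary}

\begin{proof}
The classes $[L_j]$ span a copy of the root lattice, on which the Weyl group acts faithfully. So $\ker\rho$ consists of pure braids. The abelianization of the pure braid group is free abelian on the roots up to sign. Its basis is represented by conjugates of squares of the standard generators. The homomorphism of Theorem \ref{infinite}.a sends these to distinct basis elements.
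\end{proof}

\begin{remark}
The Lefschetz hypothesis is used only in Lemma \ref{wang}, to ensure that the bundle of a relation is Hamiltonian. We do not know whether it can be removed. We make no assertion about the order of twists along non-admissible spheres, which can be two (see \cite{Se08}).
\end{remark}

\section{Appendix. Proof of Lemma \ref{classical}}

Let $K=-c_1(X)$. Choose a generic compatible almost complex structure $J$. Every simple $J$-holomorphic sphere $\Sigma$ is then regular, so $K\cdot\Sigma\le-1$. Each exceptional class $E_l$ is represented by an embedded $J$-holomorphic sphere \cite[Chapter 13]{MS17}, and these spheres are disjoint. We claim that there are no other simple spheres.

The adjunction inequality gives $\Sigma^2\ge-K\cdot\Sigma-2\ge-1$. If $\Sigma^2=-1$, then $\Sigma$ is embedded and exceptional. By positivity of intersections it is one of the spheres above. Suppose instead that $\Sigma^2\ge0$. Then $\Sigma$ has non-negative intersection with every $J$-holomorphic curve.

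If $b^+>1$, Taubes' theorem \cite{Ta} says that $K$ is zero or is represented by a $J$-holomorphic curve. Hence $K\cdot\Sigma\ge0$, a contradiction.

If $b^+=1$, write $K=K_0+\sum E_l$, where $K_0$ is the canonical class of the minimal model. This model is neither rational nor ruled, so Liu's theorems \cite{Liu} give $K_0^2\ge0$ and $K_0\cdot[\om]\ge0$. Thus $K_0$ and $[\Sigma]$ both lie in the closed forward light cone, and $K_0\cdot\Sigma\ge0$. Also $E_l\cdot\Sigma\geq0$ for all $l$. Again we get the contradiction $K\cdot\Sigma\ge0$. This proves the claim.

It follows that every non-constant $J$-stable map of genus zero represents a positive multiple of some $E_l$. So $\GW^X_A=0$ for all other non-zero classes $A$. If $A$ is a positive multiple of $E_l$, then $b(A)=0$, and $\GW^X_A(b,v,w)=0$ by the divisor axiom. Only $A=0$ contributes to $b*v$, which is therefore $b\cup v$. \qed

\end{document}
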